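# LQG Control with Nonclassical Information Structures Is Provably Intractable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the complexity of two-stage stochastic control problems with linear observations, Gaussian noise, quadratic cost and unrestricted policies. With two controllers, approximating the optimal cost is NP-hard, both for the vector Bansal–Başar problem and for the vector Witsenhausen problem with matrix weights. With three controllers the problem is NEXP-complete. Hardness holds for polynomially bounded data and inverse-polynomial accuracy. It follows, with no complexity assumption, that three-controller LQG problems admit no polynomial-time algorithm, no efficiently solvable tight convex relaxation, and no short certificates of optimality in general. The main tool is a rigidity theorem: a nearly optimal code for the vector Gaussian test channel is nearly linear, with constants polynomial in the dimension.

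## I. MOTIVATION AND CONTRIBUTION

Consider two controllers that act in sequence and jointly minimize

$$
\mathbb E\,\kappa(x_0,u_0,u_1),\qquad u_0=\gamma_0(x_0),\quad u_1=\gamma_1(u_0+w). \tag{N}
$$

Here $x_0,w$ are independent standard Gaussian vectors, $\kappa$ is a positive definite quadratic form, and $\gamma_0,\gamma_1$ are arbitrary measurable maps. Up to scaling and an additive constant, the scalar case contains Witsenhausen's counterexample [1]. It also contains the problem solved by Bansal and Başar [2], whose cost has no product $u_0u_1$.

Kulkarni and Coleman [3] recast **N** as a nonconvex program over joint distributions. They explained the solution in [2] by the tightness of one convex relaxation, built from the data processing inequality (DPI), and proposed convex relaxation as a general method. This raises three questions.

**a)** Is there an efficiently solvable relaxation that is tight for all LQG problems with nonclassical information?

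**b)** Does the absence of products between the controls make such a problem tractable?

**c)** Failing an algorithm, can optimality always be certified concisely? The lack of sufficient conditions was already stressed by Ho [4].

To answer them we also consider the next simplest information structure, in which the first controller has two successors:

$$
\mathbb E\,\kappa(x_0,u_0,u_1,u_2),\qquad u_0=(u_{01},u_{02})=\gamma_0(x_0),\quad u_j=\gamma_j\big(x_0^{(j)},\,u_{0j}+w_j\big). \tag{T}
$$

For $j=1,2$, the vector $x_0^{(j)}$ is a prescribed, possibly empty, set of coordinates of $x_0$. The vectors $x_0,w_1,w_2$ are independent and standard Gaussian. The form $\kappa$ is positive definite and has no products of $u_1$ with $u_2$.

### A. Main new results and insights

Write $\mathrm{OPT}$ for the infimum of the cost. In the *gap problem* one is given an instance with rational coefficients and rationals $t$ and $\eta>0$. One must distinguish $\mathrm{OPT}\le t$ from $\mathrm{OPT}\ge t+\eta$. A family of instances is *well scaled* if $1/\eta$, the eigenvalues of the given cost and covariance matrices, and their inverses are polynomially bounded in the dimension.

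1. **Two controllers.** The gap problem for **N** is NP-hard on well-scaled instances with no product of $u_0$ and $u_1$ (Theorem III.2). It is also NP-hard for costs of Witsenhausen's form (Theorem III.3).
2. **Three controllers.** The gap problem for **T** is NEXP-complete, and is NEXP-hard on well-scaled instances (Theorem IV.1).

Here NEXP is nondeterministic exponential time, which is known to be strictly larger than NP. Thus for two controllers the answers to a) and b) are negative unless P = NP. For three controllers the answers to a) and c) are negative unconditionally.

The dimension is part of the input throughout. We make no claim about any fixed scalar instance.

### B. Theoretical explanation of the results

An LQG instance consists of a few matrices, so there are no probability tables in which to hide a combinatorial problem. The discrete structure has to come from optimality itself.

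The scalar Gaussian test channel has two optimal encoders, $s\mapsto\pm as$. A bank of $d$ such channels with distinct gains has $2^d$, indexed by sign vectors $b$. We prove that every nearly optimal measurable code is close to one of these. A perturbation of the cost of size $\varepsilon$ then splits them at order $\varepsilon^2$, according to any prescribed quadratic polynomial in $b$. This gives NP-hardness.

If encoder and decoder share a Gaussian vector $K$, the sign vector becomes an arbitrary *function* $b(K)$, and the polynomial can force it to satisfy a Boolean circuit. A third controller adds two effects. It forces $b(K)$ to read the signs of $K$, and it rewards agreement between neighboring orthants. The policy thereby becomes an exponentially long proof that the cost checks locally.

### C. Background and organization

Papadimitriou and Tsitsiklis [5] proved NP-completeness of a discrete analogue of Witsenhausen's problem, and Olshevsky [6] proved strong inapproximability for it. Both reductions encode the hard problem in non-Gaussian distributions. The NEXP-completeness theorem of Bernstein et al. [7] concerns finite-state decentralized control with arbitrary transition and reward tables. Hardness results such as [8] restrict the controllers to a linear class. To our knowledge, the complexity of finite-horizon LQG teams over all measurable policies has remained open.

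On the positive side there are the optimal transport formulation [9], constant-factor approximations with scalar weights [10], convergent finite models [11], and linear programming relaxations [12]. Lu and Li [13] recently determined when linear policies are optimal in the scalar counterexample, and showed that otherwise no optimal policy is definable in an o-minimal structure. Their result concerns exact representation rather than approximation of the cost.

Several ideas are borrowed. Lemma II.1 is a form of the DPI argument in [2], [3]. Detecting linearity by finite differences is in the spirit of [14]. Interactions generated at second order recall the perturbation gadgets of [15], and noise sensitivity is a familiar consistency test [16]. Section IV-A is a version of the arithmetization and low-degree test of Babai, Fortnow and Lund [17], proved here in the form we need.

Section II proves rigidity. Sections III and IV treat two and three controllers, and Section V concludes.

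## II. THE VECTOR GAUSSIAN TEST CHANNEL

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the Frobenius norm and $\|\cdot\|_2$ for the $L^2$ norm. Fix

$$A=\operatorname{diag}(a_1,\dots,a_d),\qquad \Sigma=I+A^2=\operatorname{diag}(\sigma_1,\dots,\sigma_d),$$

and a number $\Lambda\ge\max(2,d)$ such that $1/\Lambda\le a_i\le\Lambda$ and $|a_i-a_j|\ge1/\Lambda$ for $i\ne j$.

The notation $O(\cdot)$ hides absolute constants. The notations $\lesssim$ and $O_\Lambda(\cdot)$ hide factors $\Lambda^c$ with $c$ absolute. A quantity is *small* if it is at most $\Lambda^{-c}$ for a sufficiently large absolute $c$.

### A. The excess cost as a divergence

Let $S,W\sim\mathcal N(0,I_d)$ be independent. A *code* is a pair of measurable maps $f,g$ such that $X=f(S)$, $Y=X+W$ and $\hat S=g(Y)$ have finite second moments. Put

$$
\kappa_A(s,x,\hat s)=\tfrac12x^\top\Sigma^{-1}x+\tfrac12(s-\hat s)^\top\Sigma(s-\hat s),\qquad c_A=d-\tfrac12\operatorname{tr}\Sigma^{-1}.
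$$

The *excess* of the code is $\mathbb E\kappa_A-c_A$.

Let $P$ be the law of $(S,Y)$. Let $Q$ be the law under which $y\sim\mathcal N(0,\Sigma)$ and, given $y$, $s\sim\mathcal N(g(y),\Sigma^{-1})$. Define

$$
M_1=\Sigma^{-1/2}\mathbb E[YY^\top]\Sigma^{-1/2},\qquad M_2=\Sigma^{1/2}\mathbb E[(S-\hat S)(S-\hat S)^\top]\Sigma^{1/2},
$$

and $\Phi(M)=\frac12(\operatorname{tr}M-\log\det M-d)\ge0$.

**Lemma II.1.** *The excess equals $D(P\|Q)$ and is at least $\Phi(M_1)+\Phi(M_2)$. Equality holds if $f$ is linear and $\hat S=\mathbb E[S|Y]$.*

*Proof.* The densities $p,q$ have the same normalizing constant, so $\ell=\log(p/q)$ is

$$
\ell(s,y)=\tfrac12\big[y^\top\Sigma^{-1}y+(s-g(y))^\top\Sigma(s-g(y))-|s|^2-|y-f(s)|^2\big]. \tag{1}
$$

Its mean under $P$ is $\frac12\operatorname{tr}(M_1+M_2)-d$, which is the excess. In terms of differential entropy,

$$
d\log(2\pi e)=\mathsf h(S,Y)\le\mathsf h(Y)+\mathsf h(S-\hat S)\le d\log(2\pi e)+\tfrac12\log\det(M_1M_2).
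$$

Hence $\log\det(M_1M_2)\ge0$, with equality in the linear case. ∎

### B. Nearly optimal codes are nearly linear

Let $F=\mathbb E[XS^\top]$.

**Lemma II.2.** *If the excess is at most $\delta\in(0,1]$, then $\mathbb E|X-FS|^2=O\big((\operatorname{tr}\Sigma)^3\delta^{2/3}\big)$.*

*Proof.* Put $\psi(t)=\min(t^2,1)$.

*Step 1: $\ell$ stays small under shifts.* Since $te^t-e^t+1\ge\psi(t)/4$, Lemma II.1 gives $\mathbb E_Q\psi(\ell)\le4\delta$. Let $u(s,y)$ take values in $[0,1]$. From $p\le2q+2(\sqrt p-\sqrt q)^2$ and $\int(\sqrt p-\sqrt q)^2\le D(P\|Q)$ we get

$$\mathbb E_Pu\le2\,\mathbb E_Qu+2\delta.$$

Under $Q$, $s$ is Gaussian given $y$. Under $P$, $y$ is Gaussian given $s$. Hölder's inequality with exponents $10/9$ and $10$ therefore gives

$$
\mathbb E_Qu(s+\xi,y)\le e^{9\xi^\top\Sigma\xi/2}(\mathbb E_Qu)^{9/10},\qquad
\mathbb E_Pu(s,y+\zeta)\le e^{9|\zeta|^2/2}(\mathbb E_Pu)^{9/10}.
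$$

Shift $s$ under $Q$, pass to $P$, and then shift $y$. For $|\zeta|\le1$ this yields

$$
\mathbb E_P\,\psi\big(\ell(s+\xi,y+\zeta)\big)=O\big(e^{5\xi^\top\Sigma\xi}\,\delta^{4/5}\big). \tag{2}
$$

*Step 2: eliminating the decoder.* Define

$$
\nabla\phi(s)=\phi(s+\xi+\xi')-\phi(s+\xi-\xi')-\phi(s-\xi+\xi')+\phi(s-\xi-\xi').
$$

This operator annihilates affine functions. Let $e_j$ be the $j$th unit vector. By (1), $\ell(s,y+e_j)-\ell(s,y)$ is $f_j(s)$ plus an affine function of $s$. Hence $\nabla f_j(s)$ is a signed sum of eight shifted values of $\ell$. As $\psi(\sum_{i\le8}t_i)\le8\sum_i\psi(t_i)$, (2) gives

$$
\mathbb E\,\psi(\nabla f_j(S))=O\big(e^{10\xi^\top\Sigma\xi+10\xi'^\top\Sigma\xi'}\,\delta^{4/5}\big).
$$

Put $\tau^2=1/(40\operatorname{tr}\Sigma)$. Take $\xi,\xi'\sim\mathcal N(0,\tau^2I)$ and $\bar S\sim\mathcal N(0,(1-2\tau^2)I)$, all independent, and let $Z=\nabla f(\bar S)$. We have $\mathbb Ee^{10\xi^\top\Sigma\xi}\le\sqrt2$, and the density of $\bar S$ is at most twice that of $S$. Therefore

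$$\mathbb E\psi(Z_j)=O(\delta^{4/5}).$$

Each of the four points $\bar S\pm\xi\pm\xi'$ is standard Gaussian.

*Step 3: removing the truncation.* For $R\ge1$ we have $Z_j^2\le R\psi(Z_j)+(Z_j^2-R)_+$. Two applications of Jensen's inequality give

$$
\mathbb E(Z_j^2-R)_+\le\mathbb E(16f_j(S)^2-R)_+\le\mathbb E_P(16y_j^2-R)_+.
$$

Take $R=64\sigma_j\log(e/\delta)$ and $v=(16y_j^2-R)_+/(64\sigma_j)$. The variational formula for divergence gives

$$
\mathbb E_Pv\le\delta+\log\mathbb E_Qe^v\le\delta+\sqrt2\,e^{-R/(64\sigma_j)}\le2\delta.
$$

Summing over $j$, we obtain $\mathbb E|Z|^2=O(\delta^{2/3}\operatorname{tr}\Sigma)$.

*Step 4: Hermite expansion.* Let $f^{(k)}$ be the Hermite component of $f$ of degree $k$. The four points have pairwise correlations $1-2\tau^2$ or $1-4\tau^2$. Hence

$$
\mathbb E|Z|^2=4\sum_k\lambda_k\|f^{(k)}\|_2^2,\qquad\lambda_k=1-2(1-2\tau^2)^k+(1-4\tau^2)^k.
$$

Here $\lambda_0=\lambda_1=0$, $\lambda_2=8\tau^4$, and

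$$\lambda_{k+1}-\lambda_k=4\tau^2[(1-2\tau^2)^k-(1-4\tau^2)^k]\ge0.$$

Thus $\sum_{k\ge2}\|f^{(k)}\|_2^2\le\mathbb E|Z|^2/(32\tau^4)$, which is of the required size.

Finally, $f^{(1)}(s)=Fs$ and $f^{(0)}=\mathbb EX$. Centering $X$ and shifting the decoder accordingly lowers the cost by $\frac12(\mathbb EX)^\top\Sigma^{-1}\mathbb EX$. The excess remains nonnegative, so $|\mathbb EX|^2\le2\delta\operatorname{tr}\Sigma$. ∎

**Lemma II.3.** *With $G=(I+F^\top F)^{-1}F^\top$, we have $\|\mathbb E[S|Y]-GY\|_2\le\|X-FS\|_2$.*

*Proof.* The divergence of $P$ from the law of $(S,FS+W)$ is $\frac12\|X-FS\|_2^2$. By the chain rule, this bounds the average divergence of $P_{S|Y}$ from $\mathcal N(GY,(I+F^\top F)^{-1})$. The divergence of any law from a Gaussian with covariance at most $I$ is at least half the squared distance between their means. ∎

### C. Rigidity

The *sign vector* $b\in\{\pm1\}^d$ of a code is given by $b_i=\operatorname{sgn}F_{ii}$, with $\operatorname{sgn}0=1$. Put $B=\operatorname{diag}(b)$ and $\Delta=F-AB$. Define the quadratic form

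$$
q_b(\Delta)=\sum_i\frac{2a_i^2\Delta_{ii}^2}{\sigma_i^2}+\sum_{i<j}\frac{(a_i^2+a_j^2)(\Delta_{ij}^2+\Delta_{ji}^2)+4a_ia_jb_ib_j\Delta_{ij}\Delta_{ji}}{2\sigma_i\sigma_j}.
$$

It is positive definite because the $a_i$ are distinct.

**Theorem II.1.** *Every code with excess at most $\delta$ satisfies*

$$
\|\Delta\|\lesssim\delta^{1/2},\qquad\mathbb E|X-ABS|^2\lesssim\delta^{2/3}+\delta,\qquad q_b(\Delta)\le\delta+O_\Lambda(\delta^{7/6}).
$$

*Conversely, for any $b$ and any small $\Delta$, the encoder $s\mapsto(AB+\Delta)s$ with its conditional mean decoder has excess $q_b(\Delta)+O_\Lambda(\|\Delta\|^3)$.*

*Proof.* We may assume $\delta>0$. If $\delta$ is not small, the three bounds follow from $\mathbb E|X|^2\lesssim1+\delta\lesssim\delta$. So let $\delta$ be small. Replace $\hat S$ by $\mathbb E[S|Y]$, which does not increase the excess. Put

$$
R_1=\Sigma^{-1/2}(FF^\top-A^2)\Sigma^{-1/2},\qquad R_2=\Sigma^{-1/2}(F^\top F-A^2)\Sigma^{-1/2}.
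$$

The residual $X-FS$ is orthogonal to $S$ and $W$. If $N$ is its second moment matrix, then

$$
\mathbb E[YY^\top]=I+FF^\top+N,\qquad\mathbb E[(S-GY)(S-GY)^\top]=(I+F^\top F)^{-1}+GNG^\top.
$$

Moreover, $G$ has operator norm at most $1$, and $S-GY$ is the orthogonal sum of $S-\hat S$ and $\hat S-GY$. Lemmas II.2 and II.3 thus give

$$
M_1=I+R_1+O_\Lambda(\delta^{2/3}),\qquad M_2=(I+R_2)^{-1}+O_\Lambda(\delta^{2/3}). \tag{3}
$$

A small value of $\Phi(M)$ forces $M$ to be near $I$, where $\Phi(M)=\frac14\|M-I\|^2+O(\|M-I\|^3)$. By Lemma II.1 and (3),

$$
\tfrac14(\|R_1\|^2+\|R_2\|^2)\le\delta+O_\Lambda(\delta^{7/6}). \tag{4}
$$

In particular $\|F\|\lesssim1$. Now consider the identity

$$A^2F-FA^2=(A^2-FF^\top)F+F(F^\top F-A^2).$$

The left side has entries $(a_i^2-a_j^2)F_{ij}$, so $|F_{ij}|\lesssim\delta^{1/2}$ for $i\ne j$. The diagonal of $FF^\top-A^2$ then gives $\big||F_{ii}|-a_i\big|\lesssim\delta^{1/2}$. This proves the first bound, and with Lemma II.2 the second.

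Substituting $F=AB+\Delta$ shows that the left side of (4) is $q_b(\Delta)+O_\Lambda(\|\Delta\|^3)$. This proves the third bound. For a linear code, (3) has no error terms and Lemma II.1 holds with equality, which proves the converse. ∎

## III. TWO CONTROLLERS

### A. Programming the sign vector

Let

$$H(b)=h_0+\sum_ih_ib_i+\sum_{i<j}J_{ij}b_ib_j$$

have coefficients of absolute value at most $\Lambda$. Define a matrix $\Gamma$ with zero diagonal by

$$
\Gamma_{ji}=1,\qquad\Gamma_{ij}=\frac{J_{ij}(a_i^2-a_j^2)^2}{8a_ia_j\sigma_i\sigma_j}\qquad(i<j).
$$

Set

$$
\kappa_\varepsilon(s,x,\hat s)=\kappa_A(s,x,\hat s)-2\varepsilon x^\top\Gamma s+\varepsilon^2\sum_i\frac{h_ix_is_i}{a_i},
$$

$$
c_\varepsilon=c_A-\varepsilon^2h_0-\varepsilon^2\sum_{i<j}\frac{2\sigma_i\sigma_j(a_i^2+a_j^2)(\Gamma_{ij}^2+\Gamma_{ji}^2)}{(a_i^2-a_j^2)^2}.
$$

**Theorem III.1.** *Let $\varepsilon>0$ be small.*

*(i) For each $b$ there is a linear code, with encoder matrix $AB+O_\Lambda(\varepsilon)$, for which $\mathbb E\kappa_\varepsilon=c_\varepsilon+\varepsilon^2H(b)+O_\Lambda(\varepsilon^3)$.*

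*(ii) Every code with excess $\delta$ and sign vector $b$ satisfies*

$$
\mathbb E\kappa_\varepsilon\ge c_\varepsilon+\delta/2-O_\Lambda(\varepsilon^2), \tag{5}
$$

$$
\mathbb E\kappa_\varepsilon\ge c_\varepsilon+\varepsilon^2H(b)-O_\Lambda(\varepsilon^{7/3}). \tag{6}
$$

*Proof.* For every code,

$$
\mathbb E\kappa_\varepsilon=c_A+\delta-2\varepsilon\langle\Gamma,\Delta\rangle+\varepsilon^2\sum_ih_i(b_i+\Delta_{ii}/a_i). \tag{7}
$$

Inverting the $2\times2$ blocks of $q_b$ gives

$$
\min_\Delta\big[q_b(\Delta)-2\varepsilon\langle\Gamma,\Delta\rangle\big]
=-\varepsilon^2\sum_{i<j}\frac{2\sigma_i\sigma_j\big[(a_i^2+a_j^2)(\Gamma_{ij}^2+\Gamma_{ji}^2)-4a_ia_jb_ib_j\Gamma_{ij}\Gamma_{ji}\big]}{(a_i^2-a_j^2)^2}. \tag{8}
$$

The coefficient of $b_ib_j$ here is $\varepsilon^2J_{ij}$, and the minimizer has norm $\lesssim\varepsilon$. Using this minimizer in the converse part of Theorem II.1 proves (i).

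Inequality (5) follows from (7) and $\|\Delta\|\lesssim\delta^{1/2}$. Since $|H|\lesssim1$, it implies (6) unless $\delta\lesssim\varepsilon^2$. In that case Theorem II.1 gives $\|\Delta\|\lesssim\varepsilon$ and $\delta\ge q_b(\Delta)-O_\Lambda(\varepsilon^{7/3})$. Now (7) and (8) give (6). ∎

### B. The Bansal–Başar problem

**Theorem III.2.** *The gap problem for **N** is NP-hard on well-scaled instances with no products of $u_0$ and $u_1$. The eigenvalues of $\kappa$ may be confined between two positive absolute constants.*

*Proof.* We reduce from unweighted MAX-CUT [18]. Given a graph on $d$ vertices, let $H(b)$ be the sum of $b_ib_j$ over its edges. The integer $\min H$ determines the maximum cut.

Take $a_i=1+i/d$, $\Lambda=2d$ and $\kappa=\kappa_\varepsilon+|s|^2$. Since $2\le\sigma_i\le5$, the eigenvalue claim holds for small $\varepsilon$. By Theorem III.1,

$$\mathrm{OPT}=c_\varepsilon+d+\varepsilon^2\min_bH(b)+O_\Lambda(\varepsilon^{7/3}).$$

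Choose $\varepsilon=\Lambda^{-c}$, with $c$ a large absolute integer, so that the error is at most $\varepsilon^2/4$. Consecutive values of $\min H$ are then separated by a gap $\eta=\varepsilon^2/2$. All data are rational and computable in polynomial time. ∎

*Remark III.1 (The source of hardness).* In these instances linear policies are optimal to within the gap. The difficulty lies in choosing the signs. The tractability found in [2] therefore does not extend to matrix weights, although the product $u_0u_1$ is still absent. □

### C. The Witsenhausen problem

Write $|z|_C^2=z^\top Cz$.

**Theorem III.3.** *Let $x_0\sim\mathcal N(0,C)$, $w\sim\mathcal N(0,I)$ and*

$$\kappa=|u_0-x_0|_{C_0}^2+|u_0-u_1|_{C_1}^2,$$

*where $C,C_0,C_1$ are positive definite. The gap problem is NP-hard on well-scaled instances of this form.*

*Proof.* Start from an instance constructed above and put $\Omega=2\varepsilon\Sigma\Gamma$. Up to a known constant, its expected cost is that of

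$$\tilde\kappa=\tfrac12|x-\Omega s|^2_{\Sigma^{-1}}+\tfrac12|s-\hat s|_\Sigma^2.$$

Let $\tilde J$ be the optimal value for $\tilde\kappa$. For small $\tau>0$ and an independent standard Gaussian $S'$, set

$$x_0=(\Omega S+\tau S',\ \tau S),\qquad u_0=(X,\tau X'),\qquad u_1=(U,\tau\hat S).$$

The second controller observes $(X+W,\ \tau X'+W')$. The cost

$$
\tfrac12|X-\Omega S-\tau S'|_{\Sigma^{-1}}^2+\tau^{-2}|X'-S|^2+\tau^2|X-U|^2+\tfrac12|X'-\hat S|_\Sigma^2
$$

has the required form. Taking $X'=S$ and $U=X+W$ shows that $\mathrm{OPT}\le\tilde J+O_\Lambda(\tau^2)$.

Conversely, a nearly optimal policy has $\|X'-S\|_2\lesssim\tau$. Its cost is thus at least $\mathbb E\tilde\kappa(S,X,\hat S)-O_\Lambda(\tau)$. Clip each coordinate of $\hat S$ to $[-\tau^{-1/4},\tau^{-1/4}]$. This increases $\mathbb E\tilde\kappa$ by at most

$$2\sum_j\sigma_j\,\mathbb E\big[S_j^2;\,|S_j|>\tau^{-1/4}\big]\lesssim\tau^{1/2}.$$

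Next give the decoder $W'$ in place of $\tau X'+W'$. Conditionally on $x_0$, the law of its observation moves by at most $\tau|X'|/2$ in total variation. Because of the clipping, $\mathbb E\tilde\kappa$ changes by $O_\Lambda(\tau^{1/2})$. Now $S'$ and $W'$ are independent randomization and can be fixed at their best values. Hence $\mathrm{OPT}\ge\tilde J-O_\Lambda(\tau^{1/2})$.

A sufficiently small inverse-polynomial $\tau$ preserves half the gap. ∎

## IV. THREE CONTROLLERS

### A. A labeling problem on the hypercube

**Definition IV.1.** An instance of *cube labeling* is a Boolean circuit whose inputs are a vertex $z\in\{0,1\}^n$ and strings $c_1,\dots,c_n\in\{0,1\}^m$. A *labeling* assigns an $m$-bit string to every edge of the hypercube. A vertex *accepts* if the circuit accepts it together with the labels of its $n$ edges, listed by direction.

We first record a low-degree test. Let $\mathbb F$ be a field of size $q\ge2k(D+1)$, and fix degrees $D_1,\dots,D_k\le D$. A polynomial is *admissible* if it has degree at most $D_i$ in its $i$th variable. For $\phi:\mathbb F^k\to\mathbb F$, let $\operatorname{dist}\phi$ be its relative Hamming distance to the admissible polynomials. Let $\eta_i$ be the fraction of lines in direction $i$ on which $\phi$ is not a polynomial of degree at most $D_i$.

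**Lemma IV.1.** *With $\theta=1/(8(D+1))$, we have $\min(\operatorname{dist}\phi,\theta)\le2\sum_i\eta_i$.*

*Proof.* Put $\lambda=1-(D+1)/q$, so that $\lambda^k\ge1/2$. Let $\delta_x$ be the distance for the slice on which the first variable equals $x$. By induction from the trivial case $k=0$, it suffices to prove

$$\lambda\min(\operatorname{dist}\phi,\theta)\le\eta_1+\operatorname{avg}_x\min(\delta_x,\theta).$$

This is clear if $\eta_1\ge\theta$, or if at most $D$ slices have $\delta_x<\theta$. Otherwise choose $D_1+1$ such slices, and interpolate their nearest polynomials by an admissible polynomial $\chi$.

Let $\zeta$ be the fraction of lines in direction $1$ on which $\phi$ is a polynomial of degree at most $D_1$ different from $\chi$. On such a line $\phi\ne\chi$ in one of the chosen slices, so $\zeta\le(D+1)\theta=1/8$. On every slice, therefore, $\phi$ is within $\eta_1+\zeta<1/4$ of $\chi$. Distinct admissible polynomials differ on at least half of a slice, so $\chi$ is the nearest one on every slice.

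Let $\delta'_x$ be the part of $\delta_x$ contributed by the lines counted in $\zeta$. Then $\delta'_x\le\zeta$ and $\operatorname{avg}\delta'_x\ge\lambda\zeta$. Hence $\operatorname{avg}\min(\delta_x,\theta)\ge\lambda\min(\zeta,\theta)$. Since $\operatorname{dist}\phi\le\eta_1+\zeta$, the claim follows. ∎

**Lemma IV.2.** *Given an instance of cube labeling and a rational $\rho\ge1/\mathrm{poly}(n+m)$, it is NEXP-hard to distinguish the following cases.*

- *YES: under some labeling every vertex accepts.*
- *NO: under every labeling at least a fraction $\rho$ of the vertices reject.*

*Proof.* The following tiling problem is NEXP-complete [19], [7]. One is given a finite tile set $\mathcal T$, horizontal and vertical compatibility relations, a tile $t_0$, and $p$ in unary. One must decide whether the $2^p\times2^p$ grid has a compatible tiling with $t_0$ at the origin.

Put $k=4p$ and $D=|\mathcal T|+1$. Let $q$ be the least power of two with $q\ge4kD^2$, and regard $\mathcal T$ as a subset of $\mathbb F$. Write points of $\mathbb F^k$ as $\omega=(y,y')$, where Boolean values of $y,y'\in\mathbb F^{2p}$ encode grid positions.

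Let $\mathrm{eq}$, $\mathrm{hor}$, $\mathrm{ver}$ be the multilinear polynomials that indicate equality, horizontal succession and vertical succession on Boolean points. Splitting by the position of the carry writes each as a sum of at most $p$ explicit products. Let $\mathrm{bad}_h$ and $\mathrm{bad}_v$ interpolate on $\mathcal T^2$ the indicators of incompatible pairs. Define $P_1,\dots,P_5$, as polynomials in $(\omega,t,t')$, to be

$$
\mathrm{eq}(y,y')(t-t'),\quad\prod_{\tau\in\mathcal T}(t-\tau),\quad\mathrm{eq}(y,0)(t-t_0),\quad\mathrm{hor}(y,y')\,\mathrm{bad}_h(t,t'),\quad\mathrm{ver}(y,y')\,\mathrm{bad}_v(t,t').
$$

A tiling exists if and only if there are $5k+2$ polynomials $\phi(y)$, $\phi'(y')$, $\chi_{ji}(\omega)$, of individual degree at most $D$, such that

$$
P_j(\omega,\phi,\phi')=\sum_{i=1}^k\omega_i(\omega_i-1)\chi_{ji}(\omega),\qquad j=1,\dots,5. \tag{9}
$$

Indeed, at Boolean points (9) says that $\phi=\phi'$ is a tiling. Conversely, take the multilinear extension of a tiling and divide each left side successively by the $\omega_i(\omega_i-1)$. We regard $\phi$ and $\phi'$ as functions on $\mathbb F^k$ with prescribed degree zero in their unused variables.

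Identify $\mathbb F^k$ with $\{0,1\}^n$, where $n=k\log_2q$. Every hypercube edge lies in one axis-parallel line. Its label lists $5k+2$ univariate polynomials of the prescribed degrees, intended as the restrictions to that line. A vertex accepts if:

- its edges belonging to the same line have equal labels;
- its $k$ lines give the same $5k+2$ values at the vertex;
- these values satisfy (9).

This test is a circuit of polynomial size, and a tiling makes every vertex accept.

Suppose that fewer than a fraction $\rho=1/(100k^2Dq)$ of the vertices reject. Define $5k+2$ functions by the common values at accepting vertices, and by zero elsewhere. Each line is a connected subcube. So on a line with no rejecting vertex, all these functions have the prescribed degrees. Thus $\eta_i\le\rho q$, and Lemma IV.1 puts each function within $1/(50kD)$ of an admissible polynomial.

These polynomials satisfy (9) at more than half of all points. Both sides of (9) have total degree at most $kD^2\le q/4$. By the Schwartz–Zippel lemma (9) holds identically, so a tiling exists. ∎

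### B. The control problem

Fix an instance from Lemma IV.2. Define the *tag*

$$t_i(z)=\Big(\sum_{j\ne i}z_j,\ \sum_{j\ne i}jz_j\Big).$$

It takes polynomially many values. Two strings that differ in exactly one or two positions other than $i$ have different tags.

Build a circuit whose inputs are $z$ and a set $\mathcal I$ of *indicator wires*. There is one indicator $(i,l,t,c)$ for each $i\le n$, $l\le m$, tag value $t$ and $c\in\{0,1\}$. The circuit checks that the indicators have the form

$$
\mathbf 1\{t_i(z)=t,\ c_{il}=c\} \tag{10}
$$

for some bits $c_{il}$, which can be read off from them. It then checks that the labeling circuit accepts $(z,c_1,\dots,c_n)$.

Let this circuit have $d$ wires, the first $n$ carrying $z$. Represent the value of wire $j$ by $(1+b_j)/2$. Assign the penalty $xy-2(x+y)o+3o$ to a gate $o=x\wedge y$, the penalty $(x+o-1)^2$ to a gate $o=\neg x$, and the penalty $1-o$ to the output. Their sum $\Pi(b)$ is a quadratic polynomial with nonnegative integer values. It vanishes exactly on accepting computations.

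Put $L=\lceil100n^4m/\rho\rceil$. Choose a polynomially bounded integer $M$ such that

$$
\nu:=\frac{5nm}M+2n\sqrt{\frac{5nm}M}\le\frac\rho{100|\mathcal I|L^2}. \tag{11}
$$

We use two test channels. The first has dimension $d$, gains $a_i=i$, and the cost $\kappa_\varepsilon$ for $H=M\Pi$. The second has dimension $n$ and gains $a'_i=L+i$. Take a polynomially bounded $\Lambda\ge M$ that is valid for both.

The state is $x_0=(K,S)\in\mathbb R^n\times\mathbb R^d$, and the controllers act as follows.

| Controller | Observes | Chooses |
|---|---|---|
| $\gamma_0$ | $K,\ S$ | $X\in\mathbb R^d,\ X'\in\mathbb R^n$ |
| $\gamma_1$ | $K,\ X+W$ | $\hat S\in\mathbb R^d$ |
| $\gamma_2$ | $S,\ X'+W'$ | $\hat K\in\mathbb R^n,\ V\in\mathbb R^{\mathcal I}$ |

The cost is

$$
\kappa_\varepsilon(S,X,\hat S)+\kappa_{A'}(K,X',\hat K)-\varepsilon^2M\sum_{i\le n}\frac{X_iX'_i}{a_ia'_i}+\varepsilon^2\sum_{j\in\mathcal I}\Big(\frac{X_j}{a_j}-V_j\Big)^2+|S|^2+|K|^2. \tag{12}
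$$

For small inverse-polynomial $\varepsilon$ this form is positive definite, with polynomially bounded eigenvalues and inverse eigenvalues. So it is an instance of **T**.

Let $\tilde K$ be a conditionally independent copy of $K$ given $A'K+W'$. The pairs $(K_i,\tilde K_i)$ are independent standard bivariate Gaussians with correlations $r_i=a_i'^2/(1+a_i'^2)$. For measurable $b:\mathbb R^n\to\{\pm1\}^d$ and $b':\mathbb R^d\to\{\pm1\}^n$, define

$$
\mathcal H(b,b')=M\,\mathbb E\Pi(b(K))-M\sum_{i\le n}\mathbb E[b_i(K)K_i]\,\mathbb E[b'_i(S)S_i]+2\sum_{j\in\mathcal I}\Pr\big(b_j(K)\ne b_j(\tilde K)\big).
$$

**Lemma IV.3.** *For small $\varepsilon$,*

$$\mathrm{OPT}=c_\varepsilon+c_{A'}+d+n+\varepsilon^2\inf\mathcal H+O_\Lambda(\varepsilon^{7/3}).$$

*Proof.* Given $b$, put $\mu_j(y)=\mathbb E[b_j(K)\mid A'K+W'=y]$. The mean square error of this estimate is

$$
\mathrm{mmse}_j=1-\mathbb E[b_j(K)b_j(\tilde K)]=2\Pr\big(b_j(K)\ne b_j(\tilde K)\big).
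$$

*Upper bound.* Fix $b,b'$. On the first channel use the code of Theorem III.1(i) for $b(K)$. On the second use $X'=A'B'(S)K$ and its conditional mean decoder. Set

$$V_j=S_j\,\mu_j\big(B'(S)(X'+W')\big).$$

The vector $B'(S)W'$ is standard Gaussian and independent of $(K,S)$. Also

$$\mathbb E[b_i(K)S_i\,b'_i(S)K_i]=\mathbb E[b_i(K)K_i]\,\mathbb E[b'_i(S)S_i].$$

So the cost is $c_\varepsilon+c_{A'}+d+n+\varepsilon^2\mathcal H(b,b')+O_\Lambda(\varepsilon^3)$.

*Lower bound.* Take any policy within $\varepsilon^2$ of optimal. Conditionally on $K$ it is a code for the first channel, with excess $\delta(K)$ and sign vector $b(K)$. Conditionally on $S$ it is a code for the second, with excess $\delta'(S)$ and sign vector $b'(S)$.

Put $\bar\delta=\mathbb E\delta+\mathbb E\delta'$. The third term of (12) has mean $O_\Lambda(\varepsilon^2(1+\bar\delta))$. Comparing (5) with the upper bound gives $\bar\delta\lesssim\varepsilon^2$. By Theorem II.1 and Jensen's inequality,

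$$
\|X-AB(K)S\|_2+\|X'-A'B'(S)K\|_2\lesssim\varepsilon^{2/3}. \tag{13}
$$

By (6), the first two terms of (12) have mean at least

$$c_\varepsilon+c_{A'}+\varepsilon^2M\,\mathbb E\Pi(b(K))-O_\Lambda(\varepsilon^{7/3}).$$

By (13), the mean of the third is $\varepsilon^2$ times the middle term of $\mathcal H$, up to $O_\Lambda(\varepsilon^{7/3})$.

For the fourth term, consider $\mathbb E(b_j(K)S_j-V_j)^2$. Clipping $V_j$ to $[-|S_j|,|S_j|]$ does not increase it, and bounds the integrand by $4S_j^2$. Now replace the observation $X'+W'$ by $A'B'(S)K+W'$. Given $(K,S)$, its law moves by at most $\frac12|X'-A'B'(S)K|$ in total variation. By (13) and Cauchy–Schwarz, the expectation changes by $O_\Lambda(\varepsilon^{2/3})$.

Given $S$, the new observation is statistically equivalent to $A'K+W'$. So the new expectation is at least $\mathrm{mmse}_j$. Using (13) once more, together with $\mathrm{mmse}_j\le1$, we obtain

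$$\mathbb E(X_j/a_j-V_j)^2\ge\mathrm{mmse}_j-O_\Lambda(\varepsilon^{2/3}).$$

Adding these estimates proves the lemma. ∎

### C. The cost tests the labeling

The *maximal correlation* of a pair of random variables is the supremum of the correlation between square-integrable functions of its two members. For a Gaussian pair with correlation $r\ge0$ it equals $r$. Witsenhausen [20] proved that for a vector of independent pairs it equals the largest of the individual values.

**Lemma IV.4.** *Let $(\xi,\tilde\xi)$ be a standard Gaussian pair with correlation $r\in(0,1)$, conditioned on both members having a prescribed common sign. Its maximal correlation is at most $r$.*

*Proof.* The operator $T\phi(\xi)=\mathbb E[\phi(\tilde\xi)\mid\xi]$ is self-adjoint. Given $\xi$, the variable $\tilde\xi$ is a Gaussian of variance $1-r^2$ restricted to a half-line, so its variance is at most $1-r^2$. For Lipschitz $\phi$,

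$$
|(T\phi)'(\xi)|=\frac r{1-r^2}\,\big|\operatorname{Cov}(\phi(\tilde\xi),\tilde\xi\mid\xi)\big|\le r\operatorname{Lip}\phi.
$$

If $\phi$ is also centered, then $\|T^k\phi\|_2\le r^k\operatorname{Lip}\phi\cdot\sqrt{\operatorname{Var}\xi}$ for all $k$. The spectral theorem gives $\|T\phi\|_2\le r\|\phi\|_2$. Lipschitz functions are dense in $L^2$, so the bound holds for all centered $\phi$. ∎

Let $z(K)\in\{0,1\}^n$ record the signs of $K$. Let $E_i$ be the event that $z(K)$ and $z(\tilde K)$ agree outside position $i$. The signs at the various positions $j$ disagree independently, with probabilities $\arccos(r_j)/\pi$. Our choice of gains gives

$$
\arccos(r_j)/\pi\le1/L,\qquad1-r_j\ge1/(5L^2). \tag{14}
$$

Put

$$\mathcal H_0=-\frac{2Mn}\pi+4m\sum_i\Pr(E_i^c).$$

**Lemma IV.5.** *For a YES instance, $\inf\mathcal H\le\mathcal H_0$. For a NO instance, $\inf\mathcal H\ge\mathcal H_0+\rho/(2L^2)$.*

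*Proof.* Suppose first that for every $K$ the indicators have the form (10), with $z=z(K)$ and some bits $c_{il}(K)$. For each $(i,l)$ exactly one indicator is on. Hence the last term of $\mathcal H$ equals

$$
\mathcal R=4\sum_{i,l}\Pr\Big(\big(t_i(z(K)),c_{il}(K)\big)\ne\big(t_i(z(\tilde K)),c_{il}(\tilde K)\big)\Big).
$$

The tags agree on $E_i$. Outside $E_i$ they differ unless at least three signs disagree, which has probability at most $(n/L)^3$. With $p_{il}=\Pr(E_i,\ c_{il}(K)\ne c_{il}(\tilde K))$, we get

$$
0\le4m\sum_i\Pr(E_i^c)+4\sum_{i,l}p_{il}-\mathcal R\le\frac{4n^4m}{L^3}. \tag{15}
$$

*YES instances.* Let $b(K)$ be the accepting computation at the vertex $z(K)$ for a labeling accepted everywhere. Let $b'_i(S)=\operatorname{sgn}S_i$. The first term of $\mathcal H$ vanishes and the second is $-2Mn/\pi$. On $E_i$ the two vertices have the same edge in direction $i$, so every $p_{il}$ is zero. By (15), $\mathcal H\le\mathcal H_0$.

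*NO instances.* We may assume $\mathcal H(b,b')\le\mathcal H_0+1$. Each expectation in the middle term of $\mathcal H$ has absolute value at most $\sqrt{2/\pi}$. Thus $\mathcal H+2Mn/\pi$ is a sum of nonnegative terms, and it is at most $5nm$. It follows that

$$
\Pr(\Pi(b(K))\ne0)\le\frac{5nm}M,\qquad\mathbb E[b_i(K)K_i]\,\mathbb E[b'_i(S)S_i]\ge\frac2\pi-\frac{5nm}M.
$$

Reflecting coordinates of $K$ preserves the law of $(K,\tilde K)$. In bounding the last term of $\mathcal H$ we may therefore assume $\mathbb E[b_i(K)K_i]\ge0$. Then

$$\mathbb E\big[|K_i|;\ b_i(K)\ne\operatorname{sgn}K_i\big]\le5nm/M.$$

Splitting at $|K_i|=\sqrt{5nm/M}$ gives $\Pr(b_i(K)\ne\operatorname{sgn}K_i)\le2\sqrt{5nm/M}$.

Call $K$ *valid* if $b(K)$ is an accepting computation with first input $z(K)$. By (11), $K$ is invalid with probability at most $\nu$. For invalid $K$, reset the indicators to the form (10) with $z=z(K)$ and all $c_{il}=0$. This changes the last term of $\mathcal H$ by at most $4|\mathcal I|\nu$, and makes (15) applicable.

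We now extract a labeling. Fix an edge in direction $i$, and condition on both $K$ and $\tilde K$ having the signs of this edge outside position $i$. The coordinate pairs remain independent and exchangeable. By Lemma IV.4, [20] and (14), the maximal correlation of $(K,\tilde K)$ is at most $1-1/(5L^2)$.

If $c_{il}(K)$ has conditional mean $\mu$, the conditional probability that $c_{il}(K)\ne c_{il}(\tilde K)$ is therefore at least

$$\frac{2\mu(1-\mu)}{5L^2}\ge\frac{\min(\mu,1-\mu)}{5L^2}.$$

Give bit $l$ of the edge the conditionally more likely value of $c_{il}(K)$. Sum over the edges in direction $i$, and use $\Pr(E_i^c)\le n/L$. The probability that $c_{il}(K)$ differs from the corresponding label bit at $z(K)$ is then at most $5L^2p_{il}+n/L$.

If $K$ is valid and no such difference occurs, then $z(K)$ accepts. Since $z(K)$ is uniform and the instance is a NO instance,

$$\rho\le\nu+\frac{n^2m}L+5L^2\sum_{i,l}p_{il}.$$

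The first two terms on the right are each at most $\rho/100$. Hence $4\sum p_{il}\ge0.78\,\rho/L^2$. Both $4n^4m/L^3$ and $4|\mathcal I|\nu$ are at most $0.04\,\rho/L^2$. By (15), $\mathcal H\ge\mathcal H_0+0.7\,\rho/L^2$. ∎

### D. Completeness and its consequences

**Theorem IV.1.** *The gap problem for **T**, with data in binary, is in NEXP. It is NEXP-hard on well-scaled instances.*

*Proof.* For hardness, choose $\varepsilon=\Lambda^{-c}$ with $c$ so large that the error in Lemma IV.3 is at most $\varepsilon^2\rho/(8L^2)$. By Lemma IV.5, the YES and NO bounds on $\mathrm{OPT}$ are then separated by $\varepsilon^2\rho/(4L^2)$. This is inverse polynomial in the dimension. The number $\mathcal H_0$ is an explicit expression in $\pi$ and the $\arccos r_j$, so a rational threshold can be computed in polynomial time. Lemma IV.2 gives hardness.

For membership, let $N$ be the input length, and call a number *bounded* if it is at most $2^{\mathrm{poly}(N)}$ in absolute value. The eigenvalues of $\kappa$ and their inverses are bounded. So policies no worse than the zero policy have bounded second moments.

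Divide each coordinate of $x_0$ into $2^p$ equiprobable intervals. In the cost only, replace it by a rational approximation of its conditional mean on its interval. The $L^2$ error per coordinate is $2^{-\Omega(p)}$. For a suitable $p=\mathrm{poly}(N)$, Cauchy–Schwarz shows that $\mathrm{OPT}$ changes by at most $\eta/10$.

The conditional quantiles of the coordinates within their intervals are independent of the interval indices. They now serve only as randomization and can be fixed. Thus $\gamma_0$ may be taken to be a table with one row per cell. Every cell has probability $2^{-\mathrm{poly}(N)}$, so the entries of a nearly optimal table are bounded.

Since $\kappa$ has no products of $u_1$ with $u_2$, the best $\gamma_j$ for a given table is a linear function of the posterior mean of the quantized state and of $u_0$. This mean is bounded. Its Jacobian with respect to the channel output is a posterior covariance, and is also bounded. Rounding the table to polynomially many bits therefore increases the cost by at most $\eta/10$.

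A nondeterministic machine guesses the rounded table. Its cost is a sum of exponentially many Gaussian integrals, in polynomial dimension, of functions with bounded values and bounded Lipschitz constants. Riemann sums evaluate it to within $\eta/10$ in exponential time. The machine accepts if the result is at most $t+\eta/2$. ∎

**Corollary IV.1.** *For the well-scaled instances of Theorem IV.1, none of the following exists:*

*(i) a polynomial-time algorithm that approximates $\mathrm{OPT}$ to within $\eta/3$;*

*(ii) a convex relaxation, constructible and solvable in polynomial time, that is tight to within $\eta/3$;*

*(iii) a system of polynomial-length certificates, checkable in polynomial time, that exist whenever $\mathrm{OPT}\ge t+\eta$ and never when $\mathrm{OPT}\le t$;*

*(iv) such a system with the two cases interchanged.*

*Proof.* Any of (i), (ii) and (iv) would give $\mathrm{NEXP}\subseteq\mathrm{NP}$. This contradicts the nondeterministic time hierarchy theorem. Item (iii) would give $\mathrm{EXP}\subseteq\mathrm{NEXP}\subseteq\mathrm{coNP}\subseteq\mathrm{EXP}$. Since EXP is closed under complement, this again yields $\mathrm{NEXP}=\mathrm{NP}$. ∎

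*Remark IV.1 (Sufficient conditions for optimality).* Part (iii) covers Lagrange multipliers of convex relaxations, chains of information inequalities, and any other efficiently checkable argument. Whatever the method, some instances require lower-bound proofs of superpolynomial length. □

## V. CONCLUSIONS

Linear observations, Gaussian noise and quadratic cost do not make nonclassical information structures tractable. Two controllers already give an NP-hard problem. Three give a NEXP-complete one, which is as hard as general finite-state, finite-horizon decentralized control. Efficiently solvable tight relaxations, such as the one identified by Kulkarni and Coleman, must therefore rely on special structure.

Two questions remain open. The first is the exact complexity of **N**, which we have shown to be NP-hard and to lie in NEXP. The second is whether hardness persists at constant relative error.
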